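# Energy Estimates and Gravitational Collapse without Angular Derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove semi-global existence for the Einstein vacuum equations with short pulse data, assuming no bound on any angular derivative. Let the pulse have width $\delta$, amplitude $A$, and angular frequency $\Lambda$ in the Hölder sense. The solution exists down to the radius $r_*$ if $(\delta A/r_*)\log(2+\Lambda\sqrt{\delta/r_*})$ is small. This condition is sharp up to a constant factor, logarithm included. We also compute the null expansions of the solution, and find that the frequency $\delta^{-1/2}$ is the limit of validity of Christodoulou's trapped surface criterion.

## 1. Introduction

### 1.1. A Brief History

Christodoulou [Ch] showed that trapped surfaces form in vacuum from a shear $\hat\chi\sim\delta^{-1/2}$ prescribed on an outgoing cone of length $\delta$. The hard step is a semi-global existence theorem. Klainerman and Rodnianski [KR1] introduced a parabolic scaling in which angular derivatives may cost $\delta^{-1/2}$. Yu [Yu] derived the energy estimates in this setting without rotation vector fields. His Main Estimates and Existence Theorem are the starting point of this paper.

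The amplitude was raised to a small multiple of $\delta^{-1}$ in [KR2], on small angular sectors and with four angular derivatives; see also [RT]. Luk and Rodnianski [LR] removed all derivatives along the generators. An and Luk [AL] reached the scale-critical radius, using seven angular derivatives. Other proofs are in [An] and [CK], and an anisotropic trapping criterion is in [KLR]. Recently Carruth [Ca] used the parabolic rescaling to reduce smooth families of pulses to a local small data problem, and observed that the shear solves a linear wave equation to leading order.

All these works control several angular derivatives, at a frequency of at most $\delta^{-1/2}$.

### 1.2. Novelty of the Paper

We need only a Hölder modulus in the angle, of any exponent, and it enters through its logarithm. For radii of order one and $A=\delta^{-p}$, $\Lambda=\delta^{-q}$, the theorem covers every $p<1$ and every $q<\infty$. At the amplitude $\delta^{-1/2}$ of [Yu], the admissible frequency rises from $\delta^{-1/2}$ to $\exp(c\delta^{-1/2})$, and this is optimal apart from $c$. The constants are independent of the initial and final radii, so the scale-critical range of [AL] is included.

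We use five derivatives along the generators in $L^\infty$, whereas [Yu] uses two in $L^2$. The two classes of data are therefore not nested, although this costs nothing for profiles that are smooth in the rescaled null variable. We also do not construct a second optical function. The role of the double null region is played by the full domain of dependence of the data.

### 1.3. Structure of the Proof

In a thin null slab the wave equation reads $\partial_t\varphi=\partial_v^{-1}\Delta_x\varphi$. Like the heat equation, it smooths at the scale $|x|\sim\sqrt t$, if one pays a $v$-derivative for each $x$-derivative. Three devices carry this over to the Einstein equations.

1. We use a parallel frame, so that the connection solves ordinary differential equations without loss of derivatives. This goes back to [NP]. A related frame, transported in the incoming direction, is used in [CK].
2. We weight the energies by powers of $t$ determined by the signature of [KR1]. The error from differentiating a weight is controlled by the preceding Bianchi pair. All weights but one vanish on the initial cone.
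3. We average over discs of radius $\sqrt t$, as in the rough data theory of parabolic equations [KT, KL].

Section 2 states the results. Sections 3 and 4 prove existence, Section 5 treats trapped surfaces, and Section 6 proves sharpness.

## 2. Main Result

### 2.1. The Geodesic Foliation Framework

Let $0<r_*<r_0$, $u_*=r_0-r_*$ and $r=r_0-u$. For $-\delta\le s\le0$ the metric is the Minkowski metric $-4\,du\,ds+(r+s)^2d\vartheta^2$. We continue the outgoing null geodesics $L=\partial_s$ to $s>0$, with $s$ affine and $(u,\vartheta)$ constant along them. Then $L=-2\operatorname{grad}u$. Let $H_u$ be the outgoing cones and $S_{u,s}$ their sections, and put
$$\mathcal D(s_1)=\{0\le u\le u_*,\ 0\le s\le s_1\}.$$

For $s\le0$ take $e_4=L$, $e_3=\partial_u$, and an orthonormal frame $e_1,e_2$ of the spheres. Extend this frame by parallel transport along $L$. The null curvature components $\alpha,\beta,\rho,\sigma,\underline\beta,\underline\alpha$ refer to it. The form $\chi_{ab}=g(D_ae_4,e_b)$, $a,b\in\{1,2\}$, satisfies
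$$\partial_s\hat\chi+\operatorname{tr}\chi\,\hat\chi=-\alpha,\qquad \partial_s\operatorname{tr}\chi=-\tfrac12(\operatorname{tr}\chi)^2-|\hat\chi|^2.\tag{2.1}$$

The free datum is $\hat\chi_0=\hat\chi|_{H_0}$ for $s\le\delta$. It is smooth and vanishes for $s\le0$. Through the frame we regard it as a traceless symmetric tensor on the round sphere $S^2\subset\mathbb R^3$, hence as a $3\times3$ matrix.

We use Luk's local theorem [Lu]: *smooth data satisfying the constraints on two truncated null cones meeting in a sphere have a smooth vacuum development, unique in double null coordinates, on a double null strip along the whole outgoing cone.*

### 2.2. Short Pulse Ansatz

Fix $\gamma\in(0,1)$. Constants depend only on $\gamma$ unless otherwise indicated. For some $A,\Lambda\ge1$ and all $0\le k\le5$, we assume
$$|(\delta\partial_s)^k\hat\chi_0|\le\frac A{r_0},\qquad
\big|(\delta\partial_s)^k\big(\hat\chi_0(s,\vartheta)-\hat\chi_0(s,\vartheta')\big)\big|\le\frac A{r_0}\big(\Lambda|\vartheta-\vartheta'|\big)^\gamma.\tag{2.2}$$
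Set
$$\varepsilon=\frac{\delta A}{r_*},\qquad\lambda=2+\Lambda\sqrt{\delta/r_*},\qquad\ell=\log\lambda,\qquad t=\frac1r-\frac1{r_0}.$$

### 2.3. Main Result

**Existence Theorem.** *There are $c,C>0$ with the following property. If (2.2) holds and $\varepsilon\ell\le c$, there is a smooth vacuum metric on $\mathcal D(2\delta)$ which induces the given data. The domain of dependence $\mathcal K$ of the data in this space-time, on which the solution is unique, satisfies*
$$\mathcal D\big((1-C\varepsilon\ell)\delta\big)\subset\mathcal K\subset\mathcal D\big((1+C\varepsilon\ell)\delta\big).$$

**Main Estimates.** *For $u>0$ and $\varpi=(ur/\delta r_0)^{1/2}$, this solution satisfies*
$$|\alpha|+\varpi|\beta|+\varpi^2|(\rho,\sigma)|+\varpi^3|\underline\beta|+\varpi^4|\underline\alpha|\lesssim\frac A{\delta r}.$$

The smallness condition cannot be relaxed, even if one asks only for a fixed fraction of the slab.

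**Theorem 2.1 (Sharpness).** *Let $r_0=2$, $r_*=1$ and $0<\eta<1$. There is $M_0=M_0(\eta)$ such that, whenever $A$, $\delta^{-1}$ and $\varepsilon\ell$ are all at least $M_0$, some data satisfying (2.2) have one of the following properties.*

*(a) A generator of $H_0$ has a focal point before $s=\eta\delta$.*

*(b) The data extend to $s\le3\delta$, and in a development of the extension a causal curve joins $S_{0,2\delta}$ to a point of $\mathcal D(\eta\delta)$.*

*In either case $\mathcal D(\eta\delta)$ is not contained in the domain of dependence of the data.*

To describe the expansions, let $y$ be stereographic coordinates centred at $\vartheta$, with round metric $(1+|y|^2/4)^{-2}|dy|^2$. Using components in the associated orthonormal frame, define
$$\Theta(u,s,\vartheta)=\frac{r_0}{4\pi t}\int_{\mathbb R^2}(\partial_s\hat\chi_0)\Big(s-\frac{|y|^2}{4t},\,y\Big)\,dy.$$

**Theorem 2.2.** *In the setting of the Existence Theorem, the null expansions of $S_{u,s}$, for $u>0$ and $0\le s\le\delta$, satisfy*
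$$r^2\operatorname{tr}\chi=2r-\int_0^s|\Theta|^2ds'+O(\delta+\delta A^2\varepsilon\ell),\qquad r\operatorname{tr}\underline\chi=-2+O(\varepsilon r_0/u).$$

**Corollary 2.3.** *(i) If moreover $r_0\ge2r_*$, then $S_{u_*,s}$ is trapped provided*
$$\inf_\vartheta\int_0^s|r_0\hat\chi_0|^2ds'>2r_*+C\delta+C\delta A^2\big(\varepsilon\ell+(\Lambda^2\delta/r_*)^{\gamma/2}\big).$$

*(ii) Let $q>\frac12$ and $r_*=1$, and fix $r_0$ large. For all small $\delta$ there are data with $A\sim\delta^{-1/2}$, $\Lambda=\delta^{-q}$ and $\int_0^\delta|r_0\hat\chi_0|^2ds=4r_*$ on every generator, for which $\mathcal D(\delta)$ contains no closed trapped surface.*

### 2.4. Scale Invariant Formulation

By scaling, assume $r_*=1$. Then $0\le t\le t_1:=1-1/r_0$. Put $v=s/\delta$ and $x=\delta^{-1/2}y$. A *chart* is the disc $|x|\le A^{1/2}$ about any point of $S^2$, with $e_a$ proportional to $\partial_{x^a}$ for $v\le0$.

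The metric $\tilde g=\delta^{-1}g$ has the null frame $\tilde e_a=\delta^{1/2}e_a$, $\tilde e_3=e_3$, $\tilde e_4=\partial_v$. Write $(\partial_1,\partial_2,\partial_3,\partial_4)=(\partial_{x^1},\partial_{x^2},\partial_t,\partial_v)$, and assign the *weights* $w_1=w_2=1$, $w_3=2$, $w_4=0$. Define
$$E_\mu=r^{w_\mu}\tilde e_\mu=\partial_\mu+f_\mu^i\partial_i,\qquad
\Gamma_{\kappa\mu\nu}=r^{w}\tilde g(D_{\tilde e_\kappa}\tilde e_\mu,\tilde e_\nu),\quad w=w_\kappa+w_\mu+w_\nu-2.$$
The gauge gives $f_4^i=f_\mu^3=0$ and $\Gamma_{4\mu\nu}=0$.

Let $m=\tilde e_1+\mathrm i\tilde e_2$ and $\mathsf m=E_1+\mathrm iE_2$. Put $\Psi_j=r^{j+1}\psi_j$, where
$$(\psi_0,\dots,\psi_4)=(\tilde R_{4m4m},\ \tilde R_{434m},\ \tilde R_{4m\bar m3},\ \tilde R_{43\bar m3},\ \tilde R_{3\bar m3\bar m}).$$
The weights of $f_\mu^i$, $\Gamma_{\kappa\mu\nu}$ and $\Psi_j$ are $w_\mu-w_i$, $w$ and $j$. No nonzero component has negative weight. Weights add in products. The symbol $\partial^I$ denotes derivatives in $(v,x)$ only, and its weight $w(I)$ is the number of $x$-derivatives.

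Since the frame is parallel along $\partial_v$,
$$[\partial_v,E_\kappa]=-\Gamma_{\kappa4}{}^\xi E_\xi,\qquad
\partial_v\Gamma_{\kappa\mu\nu}=r^w\tilde g\big(\tilde R(\tilde e_4,\tilde e_\kappa)\tilde e_\mu,\tilde e_\nu\big)-\Gamma_{\kappa4}{}^\xi\Gamma_{\xi\mu\nu}.\tag{2.3}$$
Indices are raised with the constant frame metric. The curvature term is $r^{-1}$ times a linear combination of $\Psi_w$ and $\bar\Psi_w$, and $w\le3$.

Let $\mathring\Gamma_{a3b}=-\mathring\Gamma_{ab3}=-r\delta_{ab}$, with all other components zero. Collect the unknowns
$$U=(f,\ r\Gamma_{\kappa4\nu},\ \Gamma-\mathring\Gamma).$$
For $v\le0$ we have $E_a=(1+\delta v/r)^{-1}(1+\delta|x|^2/4)\partial_a$ and $E_3=\partial_t$. Hence $U$ and its $(v,x)$-derivatives are $O(\varepsilon)$ there. The equations take the form
$$\partial_vU=\Psi'+U+U\cdot U,\qquad\Psi'=(\Psi_0,\dots,\Psi_3),\tag{2.4}$$
$$E_3\Psi_j-\mathsf m\Psi_{j+1}=U\cdot\Psi,\qquad\partial_v\Psi_{j+1}-\bar{\mathsf m}\Psi_j=U\cdot\Psi\qquad(0\le j\le3).\tag{2.5}$$
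The suppressed coefficients depend only on $t$ and are bounded by absolute constants. No term has larger weight than the left side of its equation.

Here (2.4) is a rewriting of (2.3), and (2.5) is the vacuum Bianchi system of [NP]. In the latter, $\mathring\Gamma$ occurs only through $\tilde e_3\psi_j+\frac{j+1}2r^{-2}\Gamma_{a3a}\psi_j$. Its contribution is cancelled by differentiating the factor $r^{j+1}$.

We record two special cases. Let $X=\delta r\hat\chi$ and $Y=\delta r\operatorname{tr}\chi$. Identify $X$ with the number $X(m,m)$, keeping $|X|$ for the matrix norm. Then
$$\partial_vX+r^{-1}YX=-\Psi_0,\qquad\partial_vY=-r^{-1}\big(\tfrac12Y^2+|X|^2\big),\qquad Y|_{v=0}=2\delta.\tag{2.6}$$
Also, by (2.3), there is a real constant $c_0\ne0$ such that
$$\partial_vf_3^4=\tfrac12\Gamma_{343}+U\cdot U,\qquad\tfrac12\partial_v\Gamma_{343}=c_0r^{-1}\operatorname{Re}\Psi_2+U\cdot U.\tag{2.7}$$

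The *flat system* is (2.5) with $U=0$, so that $E_3=\partial_t$ and $\mathsf m=\eth:=\partial_1+\mathrm i\partial_2$. For $\varphi$ vanishing on $v\le0$, Kirchhoff's formula
$$K_t\varphi(v,x)=\frac1{4\pi t}\int_{\mathbb R^2}\partial_v\varphi\Big(v-\frac{|z|^2}{4t},\,x+z\Big)dz$$
solves $\partial_t\partial_vK_t\varphi=\Delta K_t\varphi$, with $K_0\varphi=\varphi$. Only $|z|^2\le4tv$ contributes. Thus $|K_t\varphi|\lesssim\sup|\partial_v\varphi|$ for $v\le3$. With $\partial_v^{-1}=\int_0^v$, the functions
$$\Psi_j^{\rm lin}=(\partial_v^{-1}\bar\eth)^jK_t(\Psi_0|_{t=0})$$
solve the flat system in the given chart, for $|x|\le A^{1/2}-4$.

### 2.5. The Bootstrap Argument

We use two choices of a local wavelength $\mathsf a$ on $S^2$, each with an associated number $\ell_*$:

- **Case I:** $\mathsf a\equiv\lambda^{-1}$ and $\ell_*=\ell$.
- **Case II:** $\mathsf a=\min(1,\lambda^{-1}+\delta^{-1/2}|\vartheta-\vartheta_0|)$ for a fixed $\vartheta_0$, and $\ell_*=1$.

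Case II is needed only for Theorem 2.1. Put
$$P(t,x)=\min\big(1,\sqrt t/\mathsf a(x)\big)^\gamma\le\bar P(t):=\min(1,\lambda\sqrt t)^\gamma,$$
$$p_0=1,\qquad p_w=Pt^{-w/2}\quad(w\ge1).$$
We consider smooth data on $H_0\cap\{v\le3\}$ such that, in every chart and for $k\le4$,
$$|\partial_v^k\Psi_0|\lesssim\varepsilon,\qquad|\partial_v^k\Psi_0(0,v,x')-\partial_v^k\Psi_0(0,v,x)|\lesssim\varepsilon P(|x'-x|^2,x).\tag{2.8}$$

Let $V\in C([0,t_1])\cap C^1((0,t_1])$ satisfy $0<V\le3=V(0)$ and $V'(t)\to-\infty$ as $t\to0$. A smooth solution on
$$\mathcal R_\tau=\{0\le t\le\tau,\ -1\le v\le V(t)\}\times S^2$$
is called *admissible* if its outer boundary is nowhere timelike, that is,
$$-V'\ge|\mathsf mv|^2-f_3^4\qquad\text{on }v=V(t),\ t>0.\tag{2.9}$$

**Proposition 2.4.** *Let $M\ge1$. There are $A_0(M)$, $c(M)$ and $C(M)$ such that the following holds if (2.8) is satisfied, $\varepsilon\ell\le M$, $A\ge A_0(M)$ and $\varepsilon\ell_*\le c(M)$.*

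*(a) Every admissible solution satisfies, in every chart and for $|x|\le10$,*
$$|\partial^IU|\lesssim\varepsilon p_{w+w(I)}\quad(|I|\le1),\qquad|\Psi_j|\lesssim\varepsilon p_j\quad(j\le4),\tag{2.10}$$
$$|\Psi_j-\Psi_j^{\rm lin}|\le C(M)\varepsilon^2\ell_*p_j\quad(j\le3).\tag{2.11}$$
*Here $w$ is the weight of the component of $U$. No constant depends on $V$.*

*(b) If (2.9) is strict for every admissible solution, then there is an admissible solution on $\mathcal R_{t_1}$.*

## 3. Preliminary Estimates

### 3.1. The Weights

Since $t^{\gamma/2}\le P\le1$, we have
$$1\le p_w\le p_{w+1},\qquad p_wp_{w'}\le p_{w+w'},\qquad t^{n/2}p_{w+n}\le p_w.\tag{3.1}$$
Moreover $\int_0^1\bar P\,dt/t=2\ell+2/\gamma$. The function $P$ changes by a bounded factor if $t$ is doubled or $x$ is moved by $O(\sqrt t)$.

**Lemma 3.1.** *For $B=B(x,d\sqrt\tau)$ with $d\ge1$,*
$$\sum_{n\ge0}\Big(\frac1{|B|}\int_BP(2^{-n}\tau,\cdot)^2\Big)^{1/2}\le C(d)\,\ell_*P(\tau,x).$$

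*Proof.* In Case I, at most $O(\ell)$ terms have $2^{-n}\tau\ge\lambda^{-2}$. The others form a geometric series.

In Case II, $|x|^{-2\gamma}$ is locally integrable in the plane. Hence the average of $\mathsf a^{-2\gamma}$ over $B$ is at most $C(d)\max(\mathsf a(x),\sqrt\tau)^{-2\gamma}$. The $n$-th term is therefore at most $C(d)2^{-n\gamma/2}P(\tau,x)$. ∎

### 3.2. Norms and Products

For a disc $B$, put
$$|\phi|_{t,B}^2=\frac1{|B|}\int_B\int_{-1}^{V(t)}|\phi|^2\,dv\,dx.$$
For $\phi$ of weight $w$, and for a family $\Phi=(\Phi_0,\dots,\Phi_4)$ with $\Phi_j$ of weight $j$, define
$$\|\phi\|_{n;t,x}=\sum_{|I|\le n}\frac{|\partial^I\phi|_{t,B(x,\sqrt t)}}{p_{w+w(I)}(t,x)},$$
$$[\Phi]_{n;\tau,x}=\sum_{j\le3}\|\Phi_j\|_{n;\tau,x}+\Big(\frac1\tau\int_{\tau/2}^\tau\|\Phi_4\|_{n;t,x}^2dt\Big)^{1/2}.$$

Rescale $B(x,\sqrt t)$ to the unit disc. By (3.1), the function $\partial^I\phi$ then has $H^{n-|I|}$ norm $\lesssim p_{w+w(I)}\|\phi\|_n$. In three dimensions $H^2\subset L^\infty$ and $H^1\subset L^4$. This proves the following lemma.

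**Lemma 3.2.** *Let $\phi,\phi'$ have weights $w,w'$. If $|I|\le1$, then $|\partial^I\phi|\lesssim p_{w+w(I)}\|\phi\|_3$ pointwise over $B(x,\sqrt t)$. If $|I|\le n$, $|I'|\le n'$ and $|I|+|I'|\le n+n'-2$, then*
$$|\partial^I\phi\,\partial^{I'}\phi'|_{t,B(x,\sqrt t)}\lesssim p_{w+w'+w(I)+w(I')}\|\phi\|_n\|\phi'\|_{n'}.$$

### 3.3. Estimates on the Connection

**Lemma 3.3.** *If $\|\Psi'\|_{3;t,x}\lesssim\varepsilon$ and $\varepsilon$ is small, then $\|U\|_{3;t,x}\lesssim\varepsilon$.*

*Proof.* For $v\ge0$, let $N(v)$ be the norm $\|U\|_{3;t,x}$ computed on $[-1,v]$. Apply $\partial^I$ to (2.4) and integrate from $v=0$, where $\partial^IU=O(\varepsilon)$. Lemma 3.2 holds uniformly on these intervals, so
$$N(v)^2\lesssim\varepsilon^2+\int_0^v(\varepsilon+N+N^2)^2dv'.$$
Continuity and Gronwall's inequality give $N\lesssim\varepsilon$. ∎

## 4. Energy Estimates

### 4.1. Energy Estimates Scheme

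The next estimate contains the smoothing effect. Its data term involves only $v$-derivatives of the single component $\Phi_0$.

**Proposition 4.1.** *Given $M'$, there are $d_0$ and $C$, depending only on $M'$, with the following property. Let $B'=B(x_1,d_0\sqrt\tau)$. Suppose that over $B'$, for $t\le\tau$, the frame satisfies (2.9), $|f_a^b|\le\frac1{10}$, and*
$$|f_3^4|+|\partial_if_3^i|+\sum_a\big(|f_3^a|^2+|f_a^4|^2+|\partial_if_a^i|^2\big)\le\omega(t),\qquad\int_0^\tau\omega\,dt\le M'.\tag{4.1}$$
*Let $n\le4$, and let $\Phi$ be smooth and vanish for $v\le0$. For $|I|\le n$ and $j\le3$, put $w=j+w(I)$ and*
$$F_{I,j}=E_3\partial^I\Phi_j-\mathsf m\,\partial^I\Phi_{j+1},\qquad G_{I,j}=\partial_v\partial^I\Phi_{j+1}-\bar{\mathsf m}\,\partial^I\Phi_j.$$
*Then $P(\tau,x_1)[\Phi]_{n;\tau,x_1}\le C\mathcal N$, where*
$$\mathcal N=\sum_{k\le n}|\partial_v^k\Phi_0|_{0,B'}+\sum_{I,j}\bigg\{\int_0^\tau t^{w/2}|F_{I,j}|_{t,B'}dt+\Big(\int_0^\tau t^w|G_{I,j}|^2_{t,B'}dt\Big)^{1/2}\bigg\}.$$

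*Proof.* For $B_d=B(x_1,d\sqrt\tau)$, set
$$\mathcal E_w(d)=\sum_{j+w(I)=w}\Big\{\sup_{t\le\tau}t^w|\partial^I\Phi_j|^2_{t,B_d}+\int_0^\tau t^w|\partial^I\Phi_{j+1}|_{t,B_d}^2dt\Big\}.$$
It suffices to prove $\mathcal E_w(1)\lesssim\mathcal N^2$ for all $w\le7$. This statement and the hypotheses are invariant under parabolic rescaling of $(t,x)$, each quantity being scaled according to its weight. We therefore take $\tau=1$ and $x_1=0$. In this proof constants may depend on $M'$ and $d$.

*Step 1: one Bianchi pair.* Let $\phi=\partial^I\Phi_j$ and $\psi=\partial^I\Phi_{j+1}$, and consider the vector field
$$J=|\phi|^2E_3+|\psi|^2\partial_v-2\operatorname{Re}(\bar\phi\psi\,\mathsf m).$$
Its coordinate divergence is
$$\operatorname{div}J=2\operatorname{Re}(\bar\phi F+\bar\psi G)+|\phi|^2\partial_if_3^i-2\operatorname{Re}(\bar\phi\psi\,\partial_i\mathsf m^i).\tag{4.2}$$
By (2.9), $J(v-V(t))\ge0$ on the outer boundary. So the flux through that boundary has the favourable sign.

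Let $T=v+|x|+C_1\int_0^t(1+\omega)$. By (4.1), $|\mathsf mT|^2\lesssim1+\omega$. For a large absolute constant $C_1$ we thus have $E_3T\ge2|\mathsf mT|^2$, and hence $J(T)\ge\frac12|\psi|^2$.

Choose $C_2$ with $\big|T-|x|\big|\le C_2$. The Lipschitz function $\zeta=(d+C_2+1-T)_+$ is at least $1$ over $B_d$. It vanishes outside $B_{d'}$, where $d'=d+2C_2+1$. Furthermore,
$$\operatorname{div}(t^w\zeta J)\le wt^{w-1}\zeta|\phi|^2-\tfrac12t^w|\psi|^2\mathbf 1_{\zeta>0}+t^w\zeta\operatorname{div}J.$$
By (4.1) and (4.2),
$$\zeta|\operatorname{div}J|\le\big(\tfrac14|\psi|^2+C|G|^2\big)\mathbf 1_{\zeta>0}+C\zeta\big(\omega|\phi|^2+|\phi||F|\big).$$
Integrate and apply Gronwall's inequality. The boundary term at $t=0$ vanishes unless $w=0$. We obtain
$$\mathcal E_w(d)\lesssim\mathcal N^2+w\sum_{j+w(I)=w}\int_0^1t^{w-1}|\partial^I\Phi_j|^2_{t,B_{d'}}dt.\tag{4.3}$$

*Step 2: the last term, for $w\ge1$.* If $j\ge1$, the integral is part of $\mathcal E_{w-1}(d')$, through the pair $(I,j-1)$.

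If $j=0$, write $\partial^I\Phi_0=\partial_a\phi'$. Here $\phi'=\partial^{I'}\Phi_0$, $|I'|\le n-1$ and $w(I')=w-1$. Then
$$\bar{\mathsf m}\phi'=\partial_v\partial^{I'}\Phi_1-G_{I',0}.$$
For compactly supported $\varphi$ on $\mathbb R^2$, we have $\|\partial_x\varphi\|_{L^2}=\|\bar\eth\varphi\|_{L^2}$. Apply this to a cutoff of $\phi'$ at fixed $(t,v)$, and absorb the terms containing $f_a^b$. This gives
$$|\partial_x\phi'|_{t,B_{d'}}^2\lesssim|\bar{\mathsf m}\phi'|^2_{t,B_{d'+1}}+\omega|\partial_v\phi'|^2_{t,B_{d'+1}}+|\phi'|^2_{t,B_{d'+1}}.$$
Multiply by $t^{w-1}$ and integrate. The term $\partial_v\partial^{I'}\Phi_1$ is controlled by the integral part of $\mathcal E_{w-1}$. The last two terms are controlled by its supremum part. Hence
$$\mathcal E_w(d)\lesssim\mathcal N^2+\mathcal E_{w-1}(d'+1).$$

By (4.3), $\mathcal E_0(d)\lesssim\mathcal N^2$. At most seven iterations finish the proof and determine $d_0$. ∎

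### 4.2. Estimates for the Linear Solution

Let $|x_1|\le\frac12A^{1/2}$. The plane wave $(\Psi_0(0,v,x_1),0,0,0,0)$ solves the flat system. Apply Proposition 4.1 to its difference with $\Psi^{\rm lin}$, taking $f=0$, $V\equiv3$ and $n=4$. Then $F=G=0$, and (2.8) gives $\mathcal N\lesssim\varepsilon P(\tau,x_1)$. Therefore
$$[\Psi^{\rm lin}]_{4;\tau,x_1}\le C_0\varepsilon,\tag{4.4}$$
where $C_0$ is independent of $M$ and $V$.

### 4.3. Estimates for the Error Terms

We prove Proposition 2.4(a). Let $\Phi=\Psi-\Psi^{\rm lin}$. We have $\Phi_0=0$ at $t=0$, and $p_w\to\infty$ as $t\to0$ for $w\ge1$. Hence $[\Phi]_{3;t,x}\to0$ uniformly. So we may assume the bootstrap bound
$$[\Psi]_{3;t,x}\le(C_0+2)\varepsilon\qquad\text{in all charts, for }|x|\le10,\ t\le\tau.\tag{4.5}$$

A change of chart changes $x$ and multiplies $\Psi_j$ by a phase. Both changes are independent of $(t,v)$ and have uniformly bounded derivatives. By (3.1), the bound (4.5) thus gives $[\Psi]_{3;t,x}\lesssim\varepsilon$ for all $|x|\le\frac12A^{1/2}$.

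Lemmas 3.3 and 3.2 now give $\|U\|_3\lesssim\varepsilon$, and (2.10) except for $\Psi_4$. The bound for $\Psi_4$ follows by integrating $\partial_v\Psi_4=\bar{\mathsf m}\Psi_3+U\cdot\Psi$.

In particular, (4.1) holds with $\omega=C\varepsilon\bar P/t$ and $M'=CM$. This fixes $d_0$. Let $|x_1|\le10$, and take $A_0(M)$ so large that $3B'\subset\{|x|\le\frac12A^{1/2}\}$.

Subtract the flat system from (2.5) and commute with $\partial^I$, $|I|\le3$. No $t$-derivative appears in a commutator, because $f_\mu^3=0$. Consequently $F_{I,j}$ and $G_{I,j}$ are sums of terms
$$\partial^{I_1}U\cdot\partial^{I_2}\Psi\quad(|I_2|\le3),\qquad\partial^{I_1}U\cdot\partial^{I_2}\Psi^{\rm lin}\quad(|I_2|\le4),$$
with $|I_1|\le3$ and $|I_1|+|I_2|\le4$. Their weights are at most $w+2$ in $F$ and at most $w+1$ in $G$. By Lemma 3.2, on $B=B(x,\sqrt t)$,
$$t^{w+2}|F|^2_{t,B}+t^{w+1}|G|^2_{t,B}\lesssim\varepsilon^2P(t,x)^2\big(\|\Psi\|_{3;t,x}+\|\Psi^{\rm lin}\|_{4;t,x}\big)^2.$$

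For $\tau'=2^{-n}\tau$, cover $B'$ by discs of radius $\sqrt{\tau'/2}$ with bounded overlap. Using (4.4) and (4.5), we get
$$\frac1{\tau'}\int_{\tau'/2}^{\tau'}\big(t^{w+2}|F|^2_{t,B'}+t^{w+1}|G|^2_{t,B'}\big)dt\lesssim\frac{\varepsilon^4}{|2B'|}\int_{2B'}P(\tau',\cdot)^2.$$
Sum the square roots over $n$. The Cauchy–Schwarz inequality and Lemma 3.1 give $\mathcal N\le C(M)\varepsilon^2\ell_*P(\tau,x_1)$. By Proposition 4.1,
$$[\Phi]_{3;\tau,x_1}\le C(M)\varepsilon^2\ell_*.$$
For small $c(M)$ this is at most $\varepsilon$. Together with (4.4), it improves (4.5) to $(C_0+1)\varepsilon$ and closes the bootstrap. Lemma 3.2 then gives (2.11). ∎

### 4.4. Continuation

We prove Proposition 2.4(b).

*Closedness.* Suppose an admissible solution exists for $t<\tau$. We work on $[\tau/2,\tau)$, where the weights play no role, and allow constants to depend on the solution. We claim that for every $n$,
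$$U,\Psi'\in L_t^\infty H^n,\qquad\Psi_4\in L^2_tH^n.$$
The case $n=3$ was just proved. Assume the claim for $n-1\ge3$.

Since $U$ is bounded, (2.4) and the Moser product estimate give $\|U\|_{H^n}\le C(1+\|\Psi'\|_{H^n})$. Commute (2.5) with up to $n$ derivatives. Terms with $n$ derivatives on $\Psi$ have a bounded coefficient, namely $U$ or $\partial U$. All other terms are bounded in $L^2$ by $C\|U\|_{H^n}\|\Psi\|_{H^{n-1}}$.

Choose $C'$ so that $J(v+C't)\ge\frac12(|\phi|^2+|\psi|^2)$. Integrate (4.2) against $e^{-N(v+C't)}$ times a partition of unity on $S^2$, and sum. For large $N$, the positive bulk term absorbs the terms of the first kind and the derivatives of the partition. Since $\|\Psi\|_{H^{n-1}}^2$ is integrable in $t$, Gronwall's inequality proves the claim.

The equations (2.5) express $\partial_t\Psi'$ through tangential derivatives. The remaining unknowns $U$ and $\Psi_4$ solve ordinary differential equations in $v$ with Minkowskian data. By induction, all $t$-derivatives are bounded too. The frame stays nondegenerate, since its matrix is block triangular and $|f_a^b|\le\frac1{10}$. So the solution extends smoothly and admissibly to $\mathcal R_\tau$.

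*Openness.* Apply Luk's theorem to the data on $\{t=\tau\}$ and $\{v=-1\}$, and pass to our gauge. The new piece is flat for $v\le0$, by uniqueness. It joins the old piece smoothly, because the equations determine all transversal derivatives from the characteristic data.

Its outer boundary is a null graph $v=W(t,\vartheta)$ with $W(\tau,\cdot)=V(\tau)$. At $t=\tau>0$, strictness of (2.9) gives
$$\partial_tW=f_3^4-|\mathsf mv|^2>V'.$$
The new piece therefore contains $\{v\le V(t)\}$ for a short time, and (2.9) persists. At $\tau=0$ the same conclusion follows from $V'\to-\infty$. ∎

### 4.5. Conclusion

We prove the Existence Theorem and the Main Estimates. Take Case I and $M=1$. After multiplying $A$ by a constant, we may assume $A\ge A_0(1)$.

Seeley's extension operator [Se] is linear, preserves smoothness and is bounded on every $C^k$. Applied in $s$, it extends $\hat\chi_0$ to $s\le3\delta$ and preserves (2.2) up to a constant. Thus on $H_0$, for $k\le5$, the function $\partial_v^kX$ is $O(\varepsilon)$ and has oscillation $O(\varepsilon\min(1,\lambda|x-x'|)^\gamma)$. By (2.6), $Y$ exists up to $v=3$ with the same bounds, and (2.8) follows.

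Take $V=3-h$, where $h(t)=C_3\varepsilon\int_0^t\bar P\,dt'/t'$. By (2.10), we can fix $C_3$ so that every admissible solution satisfies
$$|f_3^4|+|\mathsf mv|^2\le\tfrac12h'.\tag{4.6}$$
For small $c$ we have $h\le C\varepsilon\ell\le\frac12$. By (4.6), the inequality (2.9) is strict. The solution therefore exists on $\mathcal R_{t_1}\supset\mathcal D(2\delta)$.

Again by (4.6), both $t$ and $v+h(t)$ are nondecreasing along future causal curves, and their sum is increasing. So every past inextendible causal curve from a point with $0\le v\le1-h(t_1)$ meets the original data. On the other hand, the past integral curve of $E_3$ from a point with $v>1+h(t_1)$ reaches $H_0$ at $v>1$. This proves both inclusions for $\mathcal K$.

Finally, the physical curvature component of weight $j$ has size
$$\delta^{-2+j/2}r^{-j-1}|\Psi_j|\lesssim\frac A{\delta r}\Big(\frac\delta{r^2t}\Big)^{j/2}.$$
Since $r^2t=ur/r_0$, these are the Main Estimates. ∎

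## 5. Formation of Trapped Surfaces

### 5.1. Proof of Theorem 2.2

By (2.6) and (2.10), $\partial_vX=-\Psi_0+O(\varepsilon^2)$. On $H_0$, the $v$-derivative of the error is also $O(\varepsilon^2)$. At the centre of a chart, (2.11) therefore gives
$$X=K_t(X|_{t=0})+O(\varepsilon^2\ell)=\delta\,\Theta+O(\varepsilon^2\ell),\qquad|\Theta|\lesssim A.$$
The second equation in (2.6) first gives $|Y|\lesssim\delta+\varepsilon^2$. It then gives
$$rY=2r\delta-\delta^2\int_0^v|\Theta|^2dv'+O(\delta^2+\varepsilon^3\ell).$$
Dividing by $\delta$ proves the first formula.

For the second, put $n_a=f_a^4/r$. The vectors $\tilde e_a-n_a\tilde e_4$ form an orthonormal frame of $S_{u,s}$. The incoming null normal is $\tilde e_3-2n_a\tilde e_a+|n|^2\tilde e_4$. Hence $r^2\operatorname{tr}\underline\chi$ equals
$$\Gamma_{a3a}-2(E_a-f_a^4\partial_v)f_a^4$$
plus products of components of $U$ of total weight $2$. By (2.10), this is $-2r+O(\varepsilon/t)$. Since $rt=u/r_0$, the formula follows. ∎

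### 5.2. Proof of Corollary 2.3

(i) Only $|y|^2\le4t\delta\le4\delta/r_*$ contributes to $\Theta$. By (2.2),
$$|\Theta-r_0\hat\chi_0|\lesssim A(\Lambda^2\delta/r_*)^{\gamma/2}.$$
Theorem 2.2 then shows that both expansions are negative.

(ii) Choose smooth functions $\zeta_1,\zeta_2$ on $S^2$ with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_i$ vanishes near the poles $\vartheta_i=\pm1$. Let $Z_i$ be a smooth unit traceless symmetric tensor away from these poles. Let $b_1,\dots,b_4\in C_c^\infty(0,1)$ have disjoint supports and $\int b_i^2=4$. Set
$$r_0\hat\chi_0=\delta^{-1/2}\sum_{i=1}^2\big(b_i(v)\cos(\delta^{-q}\vartheta_i)+b_{i+2}(v)\sin(\delta^{-q}\vartheta_i)\big)\zeta_iZ_i.$$
These data have the stated energy, and $\varepsilon\ell\to0$ as $\delta\to0$.

We have $\int_0^\delta|\Theta|^2\le C$ independently of $r_0$. So $\operatorname{tr}\chi>0$ for $r\ge r_0/2$, if $r_0$ is large.

For $r\le r_0/2$ we have $t\ge1/r_0$. On the support of $\zeta_i$, the phase has $x$-gradient $\gtrsim\delta^{1/2-q}$ and $x$-Hessian $O(\delta^{1-q})$. One integration by parts gives $\delta^{1/2}|\Theta|\le C(r_0)\delta^{q-1/2}$. Thus $\operatorname{tr}\chi>0$ throughout $\mathcal D(\delta)$ for small $\delta$.

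Let $\Sigma\subset\mathcal D(\delta)$ be a closed spacelike surface. At a minimum of $u|_\Sigma$, the vector $L$ is normal to $\Sigma$. The expansion of $\Sigma$ along $L$ there equals $\operatorname{tr}\chi+2\Delta_\Sigma u>0$. So $\Sigma$ is not trapped. ∎

## 6. Sharpness

We prove Theorem 2.1. Here $t_1=\frac12$ and $r^{-1}=\frac12+t$. Let $\mathsf b(v)=c_1e^{-1/v}$ for $v>0$ and $\mathsf b(v)=0$ otherwise, where $c_1$ is a small absolute constant.

For $k=2,3$, let $z_k$ solve $z_k'=-\mathsf b(z_k)$, $z_k(0)=k$. Then $0<z_2<z_3$, and both decrease to zero. Fix $M\ge1$ with $z_2(M)<\eta$.

### 6.1. Reduction to Small Amplitude

Take $r_0\hat\chi_0=A\,\mathsf b(s/\delta)Z(\vartheta)$, for a fixed smooth traceless symmetric $Z\not\equiv0$. By (2.1), the function $\varphi=\exp(\frac12\int\operatorname{tr}\chi\,ds)$ solves $\partial_s^2\varphi=-\frac12|\hat\chi_0|^2\varphi$. Sturm's comparison theorem gives alternative (a) once $\varepsilon\ge\varepsilon_1(\eta)$.

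Now let $\varepsilon<\varepsilon_1$, and let $\varepsilon_0=\varepsilon_0(M)<\varepsilon_1$ be small. Decreasing $A$ or $\Lambda$ only strengthens (2.2). Replace $A$ by $\min(A,\varepsilon_0/\delta)$. If $M_0$ is large, we still have $A\ge A_0(M)$ and $\varepsilon\ell\ge M_0\varepsilon_0/\varepsilon_1\ge M$. After decreasing $\Lambda$, we may assume
$$\varepsilon\le\varepsilon_0,\qquad\varepsilon\ell=M,\qquad A\ge A_0(M).$$
In particular $\lambda$ is large, and $\lambda\le2\delta^{1/2}\Lambda$.

### 6.2. The Data

We use the classical example of a function with bounded traceless Hessian and unbounded Laplacian, $Q_0=\frac1{8\pi}|x|^2\log|x|$. It is the fundamental solution of $\Delta^2$, and $\eth^2Q_0$ is homogeneous of degree zero.

Choose $\varrho\in C_c^\infty(\mathbb R^2)$ with $\int\varrho=1$ and $0\le\varrho\le\frac1{12\pi}$. Put $\varrho_\lambda=\lambda^2\varrho(\lambda\,\cdot)$. Let $Q$ be $\varrho_\lambda*Q_0$ times a cutoff which equals $1$ on $|x|\le1$ and is supported in $|x|\le2$. Then
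$$|\eth^2Q|\lesssim1,\qquad|\partial_x\eth^2Q|\lesssim(|x|+\lambda^{-1})^{-1},\qquad\Delta^2Q=\varrho_\lambda+O(1).$$

In the chart centred at $\vartheta_0$, prescribe for $v\le3$
$$\Psi_0|_{t=0}=-\frac{8\pi}{c_0}\,\varepsilon\,\mathsf b'''(v)\,\eth^2Q(x),$$
and extend by zero to $S^2$. Recover the shear from (2.6). For $k\le5$, the function $\partial_v^kX$ is $O(c_1\varepsilon)$, with Lipschitz constant $O(c_1\varepsilon\lambda)$ in $x$. So (2.2) holds if $c_1$ is small.

Moreover (2.8) holds in Case II, where $\ell_*=1$. Proposition 2.4 therefore applies, although $\varepsilon\ell$ is large. From now on, constants may depend on $M$.

### 6.3. The Drift of the Light Cones

Since $\bar\eth^2\eth^2=\Delta^2$,
$$c_0\,\partial_v^{-2}\Psi_2^{\rm lin}=-\frac{2\varepsilon}t\int\mathsf b\Big(v-\frac{|x-x'|^2}{4t}\Big)\Delta^2Q(x')\,dx'.$$
By (2.7), (2.10) and (2.11), every admissible solution satisfies, for $|x|\le10$,
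$$f_3^4=-\frac\varepsilon t\mathcal B+O\Big(\varepsilon+\frac{\varepsilon^2\bar P}t\Big),\qquad
\mathcal B=\int\mathsf b\Big(v-\frac{|x-x'|^2}{4t}\Big)\varrho_\lambda(x')\,dx'.\tag{6.1}$$
At any other point of $S^2$, use the chart centred there. Its linear solution vanishes at the centre, so (6.1) holds with $\mathcal B=0$.

The function $\mathsf b$ is nondecreasing, and only $|x-x'|^2\le12t$ contributes to $\mathcal B$. Hence
$$0\le\mathcal B\le\mathsf b(v)\min(1,\lambda^2t)\le\mathsf b(v)\bar P.\tag{6.2}$$

Define $V$ by
$$V'=-\varepsilon\big(\mathsf b(V)+\sqrt\varepsilon\big)\frac{\bar P}t-\sqrt\varepsilon,\qquad V(0)=3.$$
Put $\theta(t)=\varepsilon\int_0^t\bar P\,dt'/t'$, so that $\theta(t_1)=2M+O(\varepsilon)$. Gronwall's inequality gives $V=z_3(\theta)+O(\sqrt\varepsilon)>0$.

We have $|\mathsf mv|^2\lesssim\varepsilon^2\bar P/t$. Together with (6.1) and (6.2), this makes (2.9) strict when $\varepsilon_0$ is small. By Proposition 2.4(b), the solution exists on $\mathcal R_{t_1}$. Its outer boundary is spacelike, so it is a development of the extended data.

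### 6.4. Conclusion

Follow the integral curve of the null vector field $E_3$ from $(t,v,x)=(0,2,0)$. As long as it stays in $\mathcal R_{t_1}$, (2.10) gives $|x|\lesssim\varepsilon\sqrt t$. Since $\varrho_\lambda$ is supported in $|x'|\lesssim\lambda^{-1}$, along the curve we have
$$|\mathcal B-\mathsf b(v)\bar P|\lesssim\varepsilon^2\bar P+\min\big(\bar P,(\lambda^2t)^{-1}\big).$$
The right side has bounded integral against $dt/t$. By (6.1), therefore, $dv/dt=-\mathsf b(v)\theta'$ up to an error of size $O(\varepsilon)$ in $L^1(dt)$. It follows that
$$v(t)=z_2(\theta(t))+O(\varepsilon).$$

Both $z_2$ and $z_3-z_2$ are bounded below by a positive constant on $[0,3M]$. For small $\varepsilon_0$, the curve thus stays in $0<v<V(t)$ and reaches $t=t_1$. There
$$v=z_2(2M)+O(\varepsilon)<\eta.$$
This is alternative (b), and Theorem 2.1 is proved. ∎
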